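# $L^p$-theory for fractional gradient PDE with measurable coefficients, and Pucci's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract**

We determine the exponents $p$ for which the Aleksandrov maximum principle holds for non-divergence form equations in the Riesz fractional gradient with measurable coefficients. At order two this proves Pucci's 1966 conjecture in every dimension. We also find the sharp lower endpoint of the $L^p$-theory of convex fully nonlinear equations and the sharp exponent in the reverse Hölder inequality of Fabes and Stroock.

## 1 Introduction

Sixty years ago, C. Pucci [18] studied the operators $A(x):D^2u=\sum a_{ij}(x)\partial_{ij}u$ in dimension $N\ge2$ whose coefficients are measurable, symmetric, and normalized by

$$\operatorname{tr}A=1,\qquad A\ge\alpha I,\tag{1.1}$$

where $0<\alpha\le 1/N$. Aleksandrov's maximum principle bounds a solution in terms of the $L^N$ norm of the right hand side. On the evidence of radial examples, Pucci conjectured that $L^N$ can be replaced by $L^p$ whenever $p$ exceeds both $N/2$ and $N(1-(N-1)\alpha)$.

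For $VMO$ coefficients, the ellipticity constant places no restriction on the exponents in the $L^p$-theory [6, 14]. Schikorra, Shieh and Spector [19] showed that in divergence form this remains true when the gradient is replaced by the Riesz fractional gradient $D^s=DI_{1-s}$, $s\in(0,1]$, where $I_{1-s}$ is the Riesz potential. One would like to know exactly which exponents survive for measurable coefficients. In divergence form this is governed by the norm of the Beurling–Ahlfors transform and its higher dimensional analogue, for which see the recent solution of Iwaniec's conjecture [1]. In non-divergence form it is Pucci's problem, which we solve here for every $s\in(0,1]$.

The role of the Hessian is played by $D^sD^su=D^2I_{2-2s}u$. For $s<1$ and smooth $u$ one has, with $c_{N,s}>0$,

$$A:D^sD^su(x)=c_{N,s}\int_{\mathbb R^N}\big(u(x+y)+u(x-y)-2u(x)\big)\frac{(N+2s)Ay\cdot y-|y|^2\operatorname{tr}A}{|y|^{N+2s+2}}\,dy.\tag{1.2}$$

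Indeed, both sides are convolutions with even distributions of degree $-N-2s$ that agree away from the origin. Thus $D^sD^su$ is defined by duality for every bounded $u$. The kernel is non-negative for all $A$ as in (1.1) precisely when $\alpha\ge1/(N+2s)$.

**Definition 1.1** *Let $\mathcal A_\alpha$ be the set of symmetric matrices satisfying (1.1). Pucci's minimal operator and Pucci's exponent are*

$$\mathcal P(X):=\min_{A\in\mathcal A_\alpha}A:X,\qquad p_\alpha:=N\big(1-(N-1)\alpha\big)\in[1,N).$$

Our main result is the following.

**Theorem 1.2** *Let $s\in(0,1]$, and if $s<1$ let $\alpha\ge1/(N+2s)$. Suppose that*

$$\max\Big\{\frac N{2s},\,p_\alpha\Big\}<p<\infty.$$

*Let $\Omega\subset\mathbb R^N$ be open and bounded, $A:\Omega\to\mathcal A_\alpha$ measurable, and $f\in L^p(\Omega)$. If $u$ is bounded and continuous on $\mathbb R^N$, $D^sD^su\in L^p_{loc}(\Omega)$, and $-A:D^sD^su\le f$ a.e. in $\Omega$, then*

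$$\sup_\Omega u\le\sup_{\mathbb R^N\setminus\Omega}u+C(\operatorname{diam}\Omega)^{2s-N/p}\|f\|_{L^p(\Omega)},\tag{1.3}$$

*where $C=C(N,s,\alpha,p)$. The estimate is false for $1\le p\le\max\{N/(2s),p_\alpha\}$.*

When $s=1$, a function in $C(\overline\Omega)$ can be extended so that the exterior supremum is $\sup_{\partial\Omega}u$, and so this case is Pucci's conjecture. Fabes and Stroock [9] obtained the estimate for $p>N-\varepsilon$, with a non-explicit $\varepsilon>0$. Astala, Iwaniec and Martin [2] proved the conjecture for $N=2$ by quasiconformal methods. Kuo and Trudinger [16] used $k$-Hessian equations to treat integer exponents; see also [20]. To our knowledge, the conjecture was open in every dimension $N\ge3$.

When $s<1$ and $\alpha=1/(N+2s)$, the operators (1.2) are, up to normalization, those of Guillen and Schwab [13]. They bounded $u$ by a product of powers of $\|f\|_{L^\infty}$ and $\|f\|_{L^N}$. Kitano [15] later obtained estimates in terms of $\|f\|_{L^p}$ alone for sufficiently large $p$. For this class Theorem 1.2 gives the exact range

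$$p>\max\Big\{\frac N{2s},\,\frac{N(1+2s)}{N+2s}\Big\}.$$

If $4s^2\le N$, and in particular if $N\ge4$, this is the same range as for the fractional Laplacian.

The exponent $p_\alpha$ also governs two other estimates, in which the restriction $p>N/(2s)$ disappears. Consider a convex or concave function $F$ on symmetric matrices with

$$F(0)=0,\qquad F(X+Y)-F(X)\ge\mathcal P(Y)\quad\text{for all }X,Y.\tag{1.4}$$

For example, $F$ may be any Bellman operator with matrices in $\mathcal A_\alpha$.

**Theorem 1.3** *For such $F$, $s\in(0,1]$ and $p_\alpha<p<\infty$, there is $C=C(N,\alpha,p)$ such that*

$$\|D^sD^su\|_{L^p(\mathbb R^N)}\le C\|F(D^sD^su)\|_{L^p(\mathbb R^N)}$$

*for all $u$ in the Bessel potential space $H^{2s,p}(\mathbb R^N)$. If $\alpha<1/N$, this fails for $F=\mathcal P$ and $p=p_\alpha$.*

**Theorem 1.4** *Let $A:\Omega\to\mathcal A_\alpha$ be measurable, and let $0\le m\in L^1_{loc}(\Omega)$ satisfy $\int m\,A:D^2v=0$ for all $v\in C_c^\infty(\Omega)$. If $1<q<p_\alpha'$, then for every cube $Q$ with $2Q\subset\subset\Omega$,*

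$$\Big(\frac1{|Q|}\int_Qm^q\Big)^{1/q}\le \frac{C(N,\alpha,q)}{|Q|}\int_{2Q}m.$$

*If $\alpha<1/N$, then $m$ need not belong to $L^{p_\alpha'}_{loc}$.*

For $s=1$, Theorem 1.3 identifies the endpoint of the theory of Caffarelli ($p>N$, see [4]) and Escauriaza [7] ($p>N-\varepsilon$). Theorem 1.4 is the sharp form of the reverse Hölder inequality of [9].

The proofs rest on a Hessian operator $S_p$ of non-integer degree $p\in(k,k+1)$, which interpolates between the $k$-Hessian and the $(k+1)$-Hessian. Those two are null Lagrangians. We show that $S_p$ retains one half of this property (Proposition 2.2), by means of an obstacle problem for the $k$-Hessian equation.

Several ideas are borrowed. Obstacle problems for linear operators were used by Ouyang, Spector and Stockdale [17] to bound the Riesz transform, and they play a part in the recent work on Iwaniec's conjecture. For $k=1$, $S_p$ is Burkholder's function, whose quasiconvexity is the subject of [12] and [1]. Our formula (2.9) is modelled on the representation of that function by Baernstein and Montgomery-Smith [3]. The use of Hessian equations for linear maximum principles comes from [16], and the passage to a Riesz potential from [13]. The main new point is the construction of $S_p$, with its inequality, for $k\ge2$.

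## 2 Estimates and proofs of the main results

We write $\mathbb T^N=\mathbb R^N/\mathbb Z^N$. The operator $\mathcal P$ is concave, Lipschitz and superadditive, and it satisfies $\mathcal P(X+tI)=\mathcal P(X)+t$ and $N\mathcal P(X)\le\operatorname{tr}X$. We use the following part of the classical theory; see [4, Chapters 4–8] and, for (iii), [8].

**Theorem 2.1 (Caffarelli, Evans, Krylov, Safonov)** *Let $F$ be convex or concave and satisfy (1.4).*

*(i) If $B$ is a ball and $g\in C(\overline B)$, then $F(D^2u)=g$ has a unique viscosity solution vanishing on $\partial B$. The map $g\mapsto u$ is continuous and compact on $C(\overline B)$.*

*(ii) If $N<r<\infty$ and $F(D^2u)=g$ in $B_2$ with $g$ continuous, then*
$$\|u\|_{W^{2,r}(B_1)}\le C(N,\alpha,r)\big(\|u\|_{L^1(B_2)}+\|g\|_{L^r(B_2)}\big).$$

*(iii) If $g\in C^\infty(\mathbb T^N)$, there are $\kappa\in\mathbb R$ and $\psi\in C^2(\mathbb T^N)$ with $F(D^2\psi)=g-\kappa$.*

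Let $S_j(X)$ be the $j$-th elementary symmetric function of the eigenvalues of $X$, divided by $\binom Nj$. For $1\le k\le N-1$ put

$$\Gamma_k:=\{X:S_1(X),\dots,S_k(X)>0\},\qquad\Phi:=S_k^{1/k}.$$

We recall some facts from [5, 21]. The set $\Gamma_k$ is an open convex cone containing the positive definite matrices, and $S_k=0$ on $\partial\Gamma_k$. On $\Gamma_k$ the function $\Phi$ is concave, and its derivative $(\Phi^{ij})$ is positive definite. Newton's inequalities $S_j^2\ge S_{j-1}S_{j+1}$ imply that on $\Gamma_k$

$$S_j\ge\Phi^j\quad(j\le k),\qquad S_{k+1}\le\Phi^{k+1}.\tag{2.1}$$

Moreover,

$$\int_{\mathbb T^N}S_j(I+D^2\varphi)=1\qquad\text{for }\varphi\in W^{2,\infty}(\mathbb T^N),\ 1\le j\le N.\tag{2.2}$$

For $X\in\overline{\Gamma_k}$ and $c\ge0$ define

$$G_c(X):=kS_{k+1}(X)-(k+1)cS_k(X)+c^{k+1}.$$

By (2.1), $G_c(X)\le0$ at $c=\Phi(X)$. On $[\Phi(X),\infty)$ the function $c\mapsto G_c(X)$ increases strictly to infinity, so it has exactly one zero $\tau(X)$ there. Uniqueness and local boundedness show that $\tau$ is continuous on $\overline{\Gamma_k}$. For $p=k+\theta$ with $0<\theta<1$ we set

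$$S_p:=\frac{\tau^\theta}{k}\big(pS_k-\theta\tau^k\big).\tag{2.3}$$

The same formula gives $S_k$ for $\theta=0$ and $S_{k+1}$ for $\theta=1$. We have $\tau(I)=S_p(I)=1$. The right hand side of (2.3) decreases in $\tau\ge\Phi$, and therefore

$$S_p\le\Phi^p\le S_1^p.\tag{2.4}$$

Let $H_p:=\max\{S_p,0\}$ on $\Gamma_k$, and $H_p:=0$ elsewhere. The central estimate is the following.

**Proposition 2.2** *Let $p\in(1,N)$ be a non-integer. If $\varphi$ is semiconcave on $\mathbb T^N$ and $D^2\varphi$ is its almost everywhere defined Hessian, then*

$$\int_{\mathbb T^N}H_p(I+D^2\varphi)\ge1.$$

Its proof requires the solution of an obstacle problem, which we construct first.

**Proposition 2.3** *Let $c>1$, and let $\varphi\in C^\infty(\mathbb T^N)$ be such that $X:=I+D^2\varphi\in\Gamma_k$ everywhere. Then there is $0\le v\in W^{2,\infty}(\mathbb T^N)$, of class $C^2$ on $V:=\{v>0\}$, such that*

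$$X+D^2v\in\Gamma_k\ \text{ and }\ \Phi(X+D^2v)=c\ \text{ in }V,\qquad\Phi(X)\le c\ \text{ outside }V.$$

**Proof.** Fix $\delta\in(0,1)$ with $X-\delta I\in\Gamma_k$ everywhere, so that $\Phi(X)\ge\delta$. For $\varepsilon\in(0,1]$ consider the problem

$$\Phi(Z)=c-\frac\varepsilon v,\qquad Z:=X+D^2v\in\Gamma_k,\qquad v>0.\tag{2.5}$$

We estimate its smooth solutions, with constants that depend only on $N$, $c$, $\delta$ and $\|\varphi\|_{C^3}$.

At a minimum point of $v$ we have $c-\varepsilon/v\ge\Phi(X)\ge\delta$. Hence $\delta\le\Phi(Z)\le c$ and $v\ge\varepsilon/c$ everywhere. At a maximum point of $\varphi+v$ we have $\Phi(Z)\le1$, so that $v\le1/(c-1)$ there. Hence $v\le C$ everywhere.

Next we bound $P:=\max|Dv|^2/v$, which we may assume to be positive. At a point where it is attained, $|Dv|^2-Pv$ has a maximum. Thus $2D^2v\,Dv=P\,Dv$, so that $P/2$ is an eigenvalue of $D^2v$, and

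$$0\ge2\Phi^{ij}v_{il}v_{jl}+2v_l\Phi^{ij}v_{ijl}-P\,\Phi^{ij}v_{ij}.$$

Here $\Phi^{ij}$ is evaluated at $Z$. Put $\mathcal T:=\sum_i\Phi^{ii}$. Differentiating (2.5) gives

$$v_l\Phi^{ij}v_{ijl}=\frac{\varepsilon|Dv|^2}{v^2}-v_l\Phi^{ij}\varphi_{ijl}\ge-C\mathcal T\sqrt P.$$

By concavity and homogeneity, $\Phi^{ij}Y_{ij}\ge\Phi(Y)>0$ for all $Y\in\Gamma_k$. Taking $Y=X-\delta I$ we find

$$\Phi^{ij}v_{ij}=\Phi(Z)-\Phi^{ij}X_{ij}\le c-\delta\mathcal T.$$

Consequently either $P\le C$, or

$$2\Phi^{ij}v_{il}v_{jl}+\tfrac12\delta P\,\mathcal T\le cP.\tag{2.6}$$

If $k=1$, the first term in (2.6) is at least $P^2/(2N)$, and $P\le C$. If $k\ge2$, the log-concavity of $S_1,\dots,S_k$ gives

$$\mathcal T=S_{k-1}\Phi^{1-k}\ge(S_1/\Phi)^{1/(k-1)}.$$

Then (2.6) bounds $S_1(Z)$. Since $|Z|\le NS_1(Z)$ on $\Gamma_2$, the eigenvalue $P/2$ is again bounded. Thus $P\le C$ in all cases.

For a unit vector $e$, consider a maximum point of $(\varphi+v)_{ee}$. At that point the concavity of $\Phi$ gives

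$$0\ge\Phi^{ij}(\varphi+v)_{eeij}\ge\partial_{ee}\big(\Phi(Z)\big)=\frac\varepsilon{v^2}\Big(v_{ee}-\frac{2v_e^2}v\Big),$$

whence $v_{ee}\le2P$. It follows that $Z\le CI$ everywhere. Since $\operatorname{tr}Z>0$, we conclude that $|Z|\le C$.

So $Z$ stays in a compact convex subset of $\Gamma_k$ that is independent of $\varepsilon$. On this set (2.5) is concave and uniformly elliptic. For fixed $\varepsilon$, the Evans–Krylov and Schauder estimates [10, Chapter 17] bound all derivatives of $v$. The linearized operator $\Phi^{ij}\partial_{ij}-\varepsilon v^{-2}$ is invertible. These bounds are uniform when $\varphi$ is replaced by $t\varphi$, $0\le t\le1$, and for $t=0$ the constant $\varepsilon/(c-1)$ is a solution. The continuity method therefore produces a smooth solution $v_\varepsilon$ of (2.5).

Along a sequence $\varepsilon\to0$, $v_\varepsilon$ converges in $C^1$ to some $0\le v\in W^{2,\infty}$. On compact subsets of $V$ the right hand side of (2.5) tends to $c$ in $C^2$. By the Evans–Krylov estimate, $v_\varepsilon\to v$ in $C^2_{loc}(V)$, which proves the assertion in $V$.

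Finally let $v(x_0)=0$ and $0<\eta<\delta/2$. Then $v_\varepsilon+\eta|x-x_0|^2$ has local minimum points $x_\varepsilon\to x_0$, and at these points $\Phi(X-2\eta I)\le\Phi(X+D^2v_\varepsilon)\le c$. Letting $\varepsilon\to0$ and then $\eta\to0$ gives $\Phi(X(x_0))\le c$. ∎

**Proof of Proposition 2.2.** Write $p=k+\theta$. Suppose first that $\varphi$ is smooth and $X=I+D^2\varphi\in\Gamma_k$ everywhere. We show that

$$\int_{\mathbb T^N}S_p(X)\ge1.\tag{2.7}$$

For $c>0$ define

$$E_c:=kS_{k+1}-G_c\,\chi_{\{c<\tau\}}=(k+1)\min\{c,\tau\}S_k-\min\{c,\tau\}^{k+1},$$

where the second equality uses $G_\tau=0$. We claim that

$$\int_{\mathbb T^N}E_c(X)\ge E_c(I).\tag{2.8}$$

Since $G_c\ge0$ for $c\ge\tau$, we always have $E_c\ge(k+1)cS_k-c^{k+1}$. Together with (2.2), this proves (2.8) for $c\le1$.

For $c>1$, take $v$ and $V$ from Proposition 2.3. By (2.2), $G_c(X)$ and $G_c(X+D^2v)$ have the same integral over $\mathbb T^N$. They agree a.e. outside $V$, because $D^2v=0$ a.e. on $\{v=0\}$. Since $\Phi(X+D^2v)=c$ in $V$, we obtain

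$$\int_VG_c(X)=\int_VG_c(X+D^2v)\le0.$$

On $V\cap\{c\ge\tau(X)\}$ we have $G_c(X)\ge0$. On $\{c<\tau(X)\}\setminus V$ we have $\Phi(X)\le c<\tau(X)$, and so $G_c(X)\le0$. Therefore

$$\int_{\{c<\tau(X)\}}G_c(X)\le\int_VG_c(X)\le0.$$

By (2.2) this gives $\int E_c(X)\ge k=E_c(I)$, and (2.8) is proved.

An integration by parts shows that

$$\int_0^\infty c^{\theta-2}E_c\,dc=\frac{k+1}{1-\theta}\int_0^\tau c^{\theta-1}(S_k-c^k)\,dc=\frac{k(k+1)}{p\,\theta(1-\theta)}\,S_p.\tag{2.9}$$

As $|E_c(X)|\le C\min\{c,1\}$, Fubini's theorem and (2.8) yield (2.7).

By approximation, (2.7) extends to $\varphi\in W^{2,\infty}$ with $X\in\overline{\Gamma_k}$ a.e. One applies it to $(1-\varepsilon)\varphi_\varepsilon$, where $\varphi_\varepsilon$ is a mollification, and uses the continuity of $S_p$ on $\overline{\Gamma_k}$.

Now let $\varphi$ be merely semiconcave. Let $\mathcal C$ be the set of positive definite $B$ with $B:Y\ge0$ for all $Y\in\Gamma_k$. The dual cone of $\Gamma_k$ consists of non-negative matrices and contains $I$. Hence $Y\in\overline{\Gamma_k}$ if and only if $B:Y\ge0$ for all $B\in\mathcal C$.

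Call a periodic upper semicontinuous function $\psi$ *admissible* if $\frac12|x|^2+\psi$ is subharmonic with respect to each operator $B:D^2$, $B\in\mathcal C$. Let $\psi$ be the supremum of all admissible functions below $\varphi$. Its upper semicontinuous regularization is admissible and lies below $\varphi$, so $\psi$ itself is admissible. Also $\psi\ge\min\varphi$.

Since $\varphi$ is semiconcave, the admissible function $\frac12\big(\psi(\cdot+h)+\psi(\cdot-h)\big)-C|h|^2$ lies below $\varphi$, and hence below $\psi$. So $\psi$ is semiconcave. Together with $\Delta\psi\ge-N$ this gives $\psi\in W^{2,\infty}$. Thus (2.7) applies to $Y:=I+D^2\psi\in\overline{\Gamma_k}$.

Let $x_0$ be a point with $\psi(x_0)<\varphi(x_0)$ at which $\psi$ has a second order Taylor polynomial $\pi$. Then $Y(x_0)\notin\Gamma_k$. Otherwise, for small $\eta$ and then small $r$, we could replace $\psi$ in $B_r(x_0)$ by

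$$\max\big\{\psi,\ \pi+\eta(r^2/2-|x-x_0|^2)\big\}$$

and obtain a larger admissible function below $\varphi$. By (2.4), it follows that $S_p(Y)\le0$ a.e. on $\{\psi<\varphi\}$. On $\{\psi=\varphi\}$ we have $Y=I+D^2\varphi$ a.e. Hence $S_p(Y)\le H_p(I+D^2\varphi)$ a.e., and the proposition follows. ∎

The next result explains the appearance of Pucci's exponent. Let $\mu_1\ge\dots\ge\mu_N$ be the eigenvalues of $X$, and let $S_j'$ be the normalized symmetric functions of $\mu_1,\dots,\mu_{N-1}$. Put $\ell(t):=(N-t)S_1'+t\mu_N$, so that

$$\ell(1)=NS_1(X),\qquad\ell(p_\alpha)=N\mathcal P(X).$$

**Proposition 2.4** *Let $p\in(1,N)$ be a non-integer. If $H_p(X)>0$, then $\ell(p)>0$. If moreover $p>p_\alpha$, then*

$$H_p(X)^{1/p}\le\frac{p-1}{p-p_\alpha}\,\mathcal P(X).$$

**Proof.** Suppose that $X\in\Gamma_k$ and $\ell(p)\le0$. Since $S_1'\ge S_1>0$, we have $\mu_N<0$. The identity

$$NS_j=(N-j)S_j'+j\mu_NS_{j-1}'$$

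shows inductively that $S_1',\dots,S_k'>0$. Let $\rho:=(S_k')^{1/k}$. By (2.1) in $N-1$ variables,

$$S_1'\ge\rho,\qquad S_{k-1}'\ge\rho^{k-1},\qquad S'_{k+1}\le\rho^{k+1},$$

where $S_N':=0$. In particular $\mu_N\le(1-N/p)\rho$, and the same identity gives

$$S_k\le\frac\theta p\,\rho^k,\qquad S_{k+1}\le-\frac{1-\theta}p\,\rho^{k+1}.$$

Thus $c:=(pS_k/\theta)^{1/k}$ satisfies $\Phi\le c\le\rho$, and

$$G_c(X)=kS_{k+1}+\frac{k(1-\theta)}p\,c^{k+1}\le0.$$

Hence $\tau\ge c$, which by (2.3) means that $S_p(X)\le0$. This proves the first assertion.

Since $\ell$ is affine and $1\le p_\alpha<p$, the inequality $\ell(p)>0$ implies $\ell(p_\alpha)\ge\frac{p-p_\alpha}{p-1}\ell(1)$. The second assertion now follows from (2.4). ∎

These propositions already imply Pucci's conjecture, as shown in Remark 2.7 below. To reach all of our theorems, we convert them into the existence of subsolutions.

**Proposition 2.5** *Let $p_\alpha<p<\infty$, let $Q$ be a cube, and let $g\ge0$ be bounded and measurable and vanish outside $Q$. Then there is $\phi\le0$, supported in $2Q$, such that*

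$$\mathcal P(D^2\phi)\ge g-C\Big(\frac1{|Q|}\int_Qg^p\Big)^{1/p}\chi_{2Q}\quad\text{a.e.},$$

*and $\phi\in W^{2,r}(\mathbb R^N)$ with $\|D^2\phi\|_{L^r}\le C_r\|g\|_{L^r}$ for every $N<r<\infty$. If $g\in C_c^\infty(Q)$, then $\phi\in C^2$.*

**Proof.** By Hölder's inequality we may assume that $p<N$ is not an integer. By scaling we may assume that $4Q$ has side one.

Let first $0\not\equiv g\in C_c^\infty(Q)$, and extend $g$ periodically. Theorem 2.1(iii) gives $\psi$ of mean zero with $\mathcal P(D^2\psi)=g-\kappa$. Integrating $\Delta\psi\ge N(g-\kappa)$ shows that $\kappa>0$. Since $\mathcal P(I+D^2\psi/\kappa)=g/\kappa$, Propositions 2.2 and 2.4 yield

$$\kappa\le\frac{p-1}{p-p_\alpha}\|g\|_{L^p(Q)}.$$

From $\Delta\psi\ge-N\kappa$ and $\int\Delta\psi=0$ we get $\|\Delta\psi\|_{L^1}\le2N\kappa$. Hence $\|\psi\|_{L^1}\le C\kappa$, and $\psi\le C_0\kappa$ by the mean value inequality.

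Theorem 2.1(ii) now gives $\|\psi\|_{W^{2,r}}\le C_r\|g\|_{L^r}$. Applied on small balls where $g=0$, it also gives $|\psi|+|D\psi|\le C\kappa$ on $2Q\setminus\frac32Q$. Take $\eta\in C_c^\infty(2Q)$ with $0\le\eta\le1$ and $\eta=1$ on $\frac32Q$, and set $\phi:=\eta(\psi-C_0\kappa)$. Then $|D^2\phi-\eta D^2\psi|\le C\kappa\chi_{2Q}$, and $\phi$ has the required properties.

A general $g$ is a bounded a.e. limit of non-negative functions in $C_c^\infty(Q)$. Since $\mathcal P$ is concave, the conclusions pass to a weak limit. ∎

We sum these local subsolutions by a Calderón–Zygmund argument. Let $M$ denote the uncentered maximal operator over open cubes.

**Proposition 2.6** *Let $p_\alpha<q<\infty$ and $t>0$. Let $f\ge0$ be bounded with compact support, and put $O:=\{M(f^q)>t^q\}$. Then there is $w\le0$, in $W^{2,r}(\mathbb R^N)$ for all finite $r$, such that $w=0$ outside $O$ and*

$$\mathcal P(D^2w)\ge f-C_1t\ \text{ a.e.},\qquad\|D^2w\|_{L^r}\le C_r\,t^{1-q/r}\|f\|_{L^q}^{q/r}\quad(1\le r<q).$$

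*The constants do not depend on $f$ or $t$.*

**Proof.** Fix $p\in(p_\alpha,q)$, and let $L$ be a large constant. For $j\ge0$ put $t_j:=L^jt$ and $O_j:=\{M(f^q)>t_j^q\}$. These sets are open and bounded, and they are empty for large $j$.

Decompose $O_j$ into Whitney cubes $Q$, such that the cubes $2Q$ lie in $O_j$ and have bounded overlap, while a fixed dilate of $Q$ meets the complement of $O_j$. The last property shows that $\int_{3Q}f^q\le Ct_j^q|Q|$. It also shows that $f^q$ has average at most $Ct_j^q$ over any cube that meets $Q$ and is not contained in $3Q$. For large $L$, the weak type inequality for $M$ therefore gives

$$|Q\cap O_{j+1}|\le\big|\{M(f^q\chi_{3Q})>t_{j+1}^q\}\big|\le CL^{-q}|Q|.$$

Apply Proposition 2.5 to $g=\chi_{Q\cap O_{j+1}}$ and sum over $Q$. By bounded overlap, the sum converges in every $W^{2,r}$ to a function $w_j\le0$ that vanishes outside $O_j$. It satisfies $\|D^2w_j\|_{L^r}\le C_r|O_j|^{1/r}$, first for $r>N$ and then for all finite $r\ge1$ by Hölder's inequality. Since $q>p$, we can fix $L$ so that superadditivity gives

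$$\mathcal P(D^2w_j)\ge\chi_{O_{j+1}}-CL^{-q/p}\chi_{O_j}\ge\chi_{O_{j+1}}-\frac1{2L}\chi_{O_j}.$$

Set $w:=2\sum_{j\ge0}t_{j+2}w_j$. As $f\le t_j$ a.e. outside $O_j$, we obtain

$$\mathcal P(D^2w)\ge\sum_{j\ge0}t_{j+1}\chi_{O_j}-2t_1\chi_{O_0}\ge f-2Lt.$$

Finally, $|O_j|\le Ct_j^{-q}\|f\|_{L^q}^q$, and the bound for $D^2w$ follows by summing a geometric series. ∎

We can now prove the theorems of the introduction, beginning with their positive assertions.

**Proof of Theorem 1.2.** By translation and scaling we may assume that $\Omega\subset B_1$ has diameter one, and we normalize $\sup_{\mathbb R^N\setminus\Omega}u=0$. The hypothesis implies $\mathcal P(-D^sD^su)\le f$.

For $\eta>0$, choose open sets with $\{u\ge\eta\}\subset\Omega_1\subset\subset\Omega_2\subset\subset\Omega$. For small $\varepsilon$ the mollifications $u_\varepsilon$ are at most $\eta$ outside $\Omega_1$, and $D^sD^su_\varepsilon\to D^sD^su$ in $L^p(\Omega_2)$. It therefore suffices to show, for smooth bounded $u$ with bounded derivatives, that

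$$\sup_{\mathbb R^N} u\le\sup_{\mathbb R^N\setminus\Omega_1}u+C\|g\|_{L^p},\qquad g:=\chi_{\Omega_2}\max\{\mathcal P(-D^sD^su),0\}.\tag{2.10}$$

Fix $r\in(N/(2s),p)$ and $t>\|g\|_{L^p}$, and apply Proposition 2.6 to $g$ with $q=p$. The set $O$ lies in a ball whose radius depends only on $N$. To the resulting function add $(C_1+1)t$ times a fixed test function equal to $|x|^2/2$ on $B_2$, and mollify. Since $\mathcal P$ is concave and $g$ is continuous in $\Omega_2$, we obtain $w\in C_c^\infty(\mathbb R^N)$ with

$$\mathcal P(D^2w)>g\ \text{ on }\overline{\Omega_1},\qquad\|w\|_{W^{2,r}(\mathbb R^N)}\le Ct.$$

Let $v:=(-\Delta)^{1-s}w$. Then $D^sD^sv=D^2w$, and $\|v\|_{L^\infty}\le Ct$ because $H^{2s,r}\subset L^\infty$.

Suppose that $u+v$ attains its supremum over $\mathbb R^N$ at a point of $\Omega_1$. At that point $B:D^sD^s(u+v)\le0$ for every $B\in\mathcal A_\alpha$. This is clear for $s=1$, and for $s<1$ it follows from the sign of the kernel in (1.2). Hence $\mathcal P(D^2w)\le\mathcal P(-D^sD^su)\le g$ there, a contradiction.

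So the supremum of $u+v$ equals its supremum outside $\Omega_1$. Letting $t\downarrow\|g\|_{L^p}$ proves (2.10). ∎

**Proof of Theorem 1.3.** The set $\Delta C_c^\infty(\mathbb R^N)$ is dense in $L^p$, and the Riesz transforms are bounded on $L^p$. Hence $D^sD^su$ is an $L^p$ limit of Hessians of test functions. Since $F$ is Lipschitz, we may assume that $s=1$ and $u\in C_c^\infty(\mathbb R^N)$.

Let $f:=F(D^2u)$, fix $q\in(p_\alpha,p)$ and $r>\max\{p,N\}$, and put $h:=M(|f|^q)^{1/q}$. Given $t>0$, apply Proposition 2.6 to $|f|$ to obtain $w$ and $O=\{h>t\}$. With $T:=C_1t$, condition (1.4) gives

$$F(D^2(u-w))\le T,\qquad F(D^2(u+w))\ge-T.$$

Let $B$ be an open ball containing $\overline O\cup\operatorname{supp}u$, and let $\beta(z):=\max\{-1,\min\{z,1\}\}$. By Theorem 2.1 and Schauder's fixed point theorem, there is $U_\varepsilon\in W^{2,r}_{loc}(B)\cap C(\overline B)$ with

$$F(D^2U_\varepsilon)=T\beta\big((U_\varepsilon-u)/\varepsilon\big)\ \text{ in }B,\qquad U_\varepsilon=0\ \text{ on }\partial B.$$

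Since $w\le0$, we have $F(D^2U_\varepsilon)=T$ on the open set $\{U_\varepsilon>u-w+\varepsilon\}\subset\subset B$. This set is empty by the maximum principle for $W^{2,N}$ functions [10, Theorem 9.1]. In the same way $U_\varepsilon\ge u+w-\varepsilon$.

By Theorem 2.1(ii), a sequence $U_\varepsilon$ converges locally uniformly to some $U\in W^{2,r}_{loc}(B)$ with $U=u$ outside $O$. The inequalities $|F(D^2U)|\le T$ hold in the viscosity sense, and hence a.e. Moreover $D^2U=D^2u$ a.e. outside $O$.

The function $U$ has compact support. Theorem 2.1(ii), extended to $W^{2,r}$ by density and applied on balls of radius tending to infinity, gives

$$\int|D^2U|^r\le C\int|F(D^2U)|^r\le Ct^r|O|+C\int_{\mathbb R^N\setminus O}|f|^r.$$

Since $|f|\le h$, it follows that

$$|\{|D^2u|>t\}|\le C|\{h>t\}|+Ct^{-r}\int_{\{h\le t\}}h^r.$$

Integrating against $t^{p-1}\,dt$ and using the maximal theorem, we find $\|D^2u\|_{L^p}\le C\|h\|_{L^p}\le C\|f\|_{L^p}$. ∎

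**Proof of Theorem 1.4.** Let $0\le g\in C_c^\infty(Q)$, and take $\phi\in C_c^2(\Omega)$ from Proposition 2.5 with $p=q'$. Then

$$0=\int m\,A:D^2\phi\ge\int_Qmg-C\Big(\frac1{|Q|}\int_Qg^{q'}\Big)^{1/q'}\int_{2Q}m,$$

and the estimate follows by duality. ∎

**Proof of the sharpness assertions.** Let first $p\le N/(2s)$. Take $A=I/N$, $\Omega=B_1$, and $u=I_{2s}f$ with $0\le f\in C_c^\infty(B_{1/2})$. Then (1.3) would imply $|x|^{2s-N}\in L^{p'}(B_{1/2})$, which is false. When $N=2s=2$, one uses the Green potential of the disc instead.

For the remaining assertions we may assume $p_\alpha>1$, and we adapt Pucci's radial example. Write $r=|x|$ and $e=x/r$, and put

$$a:=N/p_\alpha\in(1,N),\qquad A(x):=\alpha I+(1-N\alpha)\,e\otimes e.$$

Let $\zeta$ be smooth and non-increasing, with $\zeta=1$ on $(-\infty,1]$ and $\zeta=0$ on $[2,\infty)$. Define

$$\zeta_n(r):=\zeta(r)\,\zeta\big(\tfrac1n\log\tfrac1r\big),\qquad w_n(x):=-\int_{r}^\infty\rho^{1-a}\zeta_n(\rho)\,d\rho.$$

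Then $w_n\le0$ is smooth and supported in $\overline{B_2}$, and

$$D^2w_n=r^{-a}\zeta_n\,(I-a\,e\otimes e)+r^{1-a}\zeta_n'\,e\otimes e.$$

Since $A:(I-a\,e\otimes e)=\mathcal P(I-a\,e\otimes e)=0$, we have

$$A:D^2w_n=a^{-1}r^{1-a}\zeta_n',\qquad|\mathcal P(D^2w_n)|\le r^{1-a}|\zeta_n'|.$$

The positive part $f_n$ of $A:D^2w_n$ is supported in $\{e^{-2n}\le r\le e^{-n}\}$ and is bounded by $Cr^{-a}/n$. Hence $\|f_n\|_{L^{p_\alpha}}\le Cn^{1/p_\alpha-1}\to0$.

It follows that $\mathcal P(D^2w_n)$ is bounded in $L^{p_\alpha}$, whereas $\|D^2w_n\|_{L^{p_\alpha}}^{p_\alpha}\ge cn$. The functions $(-\Delta)^{1-s}w_n$ thus show that Theorem 1.3 fails at $p_\alpha$.

The functions $u_n:=-(-\Delta)^{1-s}w_n$ satisfy $-A:D^sD^su_n\le f_n$. They are non-positive outside $B_2$, since $w_n$ attains its maximum there. If (1.3) held for some $p\le p_\alpha$, then $\limsup_n\sup u_n\le0$. However, $w_n$ converges in $L^1$ to a non-zero $w\le0$. For a fixed mollifier $\omega\ge0$, the functions $u_n*\omega$ converge pointwise to $-(-\Delta)^{1-s}(w*\omega)$. This limit is positive at a minimum point of $w*\omega$, a contradiction.

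Finally, let $m:=r^{a-N}=r^{-N/p_\alpha'}$, which is not in $L^{p_\alpha'}_{loc}$. For a radial test function $v$,

$$\int m\,A:D^2v=c\int_0^\infty\big(r^{a-1}v'(r)\big)'\,dr=0.$$

By averaging over rotations, the same holds for all test functions. This proves the last assertion of Theorem 1.4. ∎

**Remark 2.7** For $s=1$ there is a shorter route, which gives an explicit constant. Let $p\in(N/2,N)$ be a non-integer and $\gamma:=2-N/p$. Suppose that $0\in\Omega\subset B_1$, that $u$ is smooth near $\overline\Omega$ with $u>0$ on $\partial\Omega$, and that $0<b<-\gamma u(0)$.

Let $\psi:=\frac b\gamma(|x|^\gamma-1)$ in $B_1$ and $\psi:=\frac b2(|x|^2-1)$ outside $B_1$. Let $U:=\min\{u,\psi\}$ in $\Omega$ and $U:=\psi$ elsewhere. Then $U=u$ near $0$ and $U=\psi$ near $\partial\Omega$. Hence $U/b-\frac12(|x|^2-1)$ is semiconcave and vanishes outside $B_1$. After periodization and scaling, Proposition 2.2 gives $\int_{B_1}H_p(D^2U)\ge b^p|B_1|$.

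In $B_1\setminus\{0\}$ the matrix $D^2\psi$ has $\ell(p)=0$, so $H_p(D^2\psi)=0$ by Proposition 2.4. Letting $b\uparrow-\gamma u(0)$, we obtain

$$-u(0)\le\frac1{\gamma|B_1|^{1/p}}\Big(\int_\Omega H_p(D^2u)\Big)^{1/p}.\tag{2.11}$$

This is Aleksandrov's inequality with $H_p$ in place of the determinant. If $p>p_\alpha$, then Proposition 2.4 and mollification give (1.3) with

$$C=\frac{p-1}{(p-p_\alpha)(2-N/p)\,|B_1|^{1/p}}.$$

Inequality (2.11) also applies to the ellipticity condition $\lambda I\le A\le\Lambda I$ used in [19], provided that $K:=\Lambda/\lambda\ge(N-1)^2$. Put $\alpha:=1/(K+N-1)$, so that $p_\alpha=NK/(K+N-1)\ge N-1$. Matrices in $\Gamma_{N-1}$ have at most one negative eigenvalue [11, 21]. Hence, for $p_\alpha<p<N$, we have $A:X\ge N\lambda\mathcal P(X)$ whenever $H_p(X)>0$. The radial example above has ellipticity ratio $K$, so the exact range for this class is $p>NK/(K+N-1)$. For smaller $K$ we make no claim of sharpness in this normalization.
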